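\documentclass{amsart}
\usepackage{amssymb}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\CI{C^\infty}
\newcommand\cS{\mathcal S}
\newcommand\cA{\mathcal A}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\re{\operatorname{Re}}
\newcommand\supp{\operatorname{supp}}
\newcommand\WF{\operatorname{WF}}
\newcommand\ep{\epsilon}
\newcommand\pa{\partial}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}
\title{Inverse scattering on asymptotically de Sitter spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Klein--Gordon scattering operators of an asymptotically de Sitter space, taken for all masses, determine the space up to isometry, together with a potential. The metric is only assumed smooth. There is no hypothesis of analyticity, symmetry or smallness, and none on curvature or conjugate points. If the Taylor series at future infinity is known, or if there is no potential and light does not refocus, then any bounded infinite set of masses suffices. In dimension at least three, no finite set does.
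\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a compact connected manifold of dimension $n=d+1\geq 2$ whose boundary is a disjoint union $Y=Y_-\cup Y_+$, and let $x$ be a boundary defining function. We call a smooth metric $g$ of signature $(1,d)$ on $X^\circ$ \emph{asymptotically de Sitter} if
\begin{itemize}
\item[(H1)] on a collar $[0,\ep)_x\times Y$ one has
\[
g=\frac{dx^2-h(x)}{x^2},
\]
with $h(x)$ a smooth family of Riemannian metrics on $Y$;
\item[(H2)] there is $T\in\CI(X)$, equal to $\pm1$ on $Y_\pm$, whose differential is everywhere timelike for $x^2g$.
\end{itemize}
These are the spaces studied by Vasy \cite{V}. His metrics take the form (H1) in a suitable collar, as in Riemannian signature \cite{GL}, and his assumptions on the null geodesic flow imply (H2), see \cite[Section~1]{V}. We regard the collar as part of the structure, and $T$ increases towards the future.

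Let $V\in x\CI(X)$ be real, let $\Box=-\operatorname{div}_g\nabla_g$, and consider smooth solutions of the Klein--Gordon equation
\[
(\Box-V-\lambda)u=0,\qquad \lambda\in\RR.
\]
We refer to $\lambda$, the square of the physical mass, simply as the mass. Put $s_\pm=\frac d2\pm\sqrt{\frac{d^2}4-\lambda}$. If $s_+-s_-$ is not an integer, then
\[
u=x^{s_+}v_++x^{s_-}v_-,\qquad v_\pm\in\CI(X).
\]
At the \emph{resonant masses} $\lambda_J=(d^2-J^2)/4$, $J=1,2,\dots$, the function $v_-$ is instead, near $Y$, a polynomial in $x$ of degree less than $J$ plus an element of $x^J\log x\,\CI(X)$. For $\lambda=d^2/4$ one replaces $x^{s_-}$ by $x^{s_-}\log x$. In all cases the boundary values of $v_\pm$ at either end parametrize the solutions. This is proved in \cite{V} for $V=0$; see Section~\ref{sec:direct} for general $V$. One obtains the scattering operator
\[
\cS(\lambda):(v_+,v_-)|_{Y_-}\longmapsto (v_+,v_-)|_{Y_+},
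\]
the inverse of the operator so named in \cite{V}.

Vasy showed that for $V=0$ and $s_+-s_-\notin\ZZ$ this is a Fourier integral operator which quantizes the scattering relation of light rays. We show that the family $\cS(\lambda)$ determines the whole spacetime.

\begin{thm}\label{thm:main}
Let $(X_j,g_j)$, $j=1,2$, be asymptotically de Sitter spaces with the same boundary manifolds $Y_\pm$ and with potentials $V_j$. Suppose that $\cS_1(\lambda)=\cS_2(\lambda)$ for all $\lambda\in\RR$. Then there is a diffeomorphism $\Phi:X_1\to X_2$, equal to the identity in the collars near $Y$, such that
\[
\Phi^*g_2=g_1,\qquad \Phi^*V_2=V_1.
\]
\end{thm}

The boundary metrics $h_j(0)$ are not assumed to agree. Theorem~\ref{thm:main} is the case $\Lambda=\RR$ of part (b) of the following more precise result.

\begin{thm}\label{thm:Lambda}
(See Section~\ref{sec:recovery}.) Let $\Lambda\subset\RR$ have a finite accumulation point, and suppose that $\cS_1(\lambda)=\cS_2(\lambda)$ for $\lambda\in\Lambda$. Then the conclusion of Theorem~\ref{thm:main} holds under any one of the following conditions.
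\begin{itemize}
\item[(a)] The pairs $(h_1,V_1)$ and $(h_2,V_2)$ have the same Taylor series at $Y_+$.
\item[(b)] $\Lambda$ contains every resonant mass which is an $L^2$ eigenvalue of infinite multiplicity of $\Box_{g_1}-V_1$.
\item[(c)] $V_1=0$, and for a dense set of $(y,\eta)\in S^*Y_+$ the two light rays of $g_1$ which reach $y$ with tangential directions $\pm\eta$ come from different points of $Y_-$.
\end{itemize}
\end{thm}

Conditions (b) and (c) place no restriction on the second space. An infinite set of masses is necessary:

\begin{thm}\label{thm:finite}
(See Section~\ref{sec:finite}.) Let $n\geq3$ and let $\Lambda\subset\RR$ be finite. There are uncountably many pairwise non-isometric asymptotically de Sitter metrics on $[-1,1]\times\mathbb S^{d}$, all equal to the de Sitter metric near the boundary, whose scattering operators (with $V=0$) agree at every $\lambda\in\Lambda$.
\end{thm}

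Thus for $n\geq 3$ a bounded set of masses distinguishes all spaces with the same Taylor series at infinity if and only if it is infinite.

\begin{rem}
De Sitter space is $(0,\pi)_\theta\times\mathbb S^d$ with metric $(d\theta^2-g_{\mathbb S^d})/\sin^2\theta$. Its light rays refocus at antipodal points, so (c) fails. On the other hand, (c) holds for every asymptotically de Sitter metric conformal to $d\theta^2-g_{\mathbb S^d}$ on $(0,\Theta)\times\mathbb S^d$ with $\Theta\notin\pi\ZZ$. The resonant masses in (b) are used only to find the Taylor series at $Y_+$, where they play the part of the norming constants in inverse scattering on the line \cite{DT}. We do not know whether they can always be omitted.
\end{rem}

For asymptotically hyperbolic manifolds, Joshi and S\'a Barreto \cite{JS} recovered the Taylor series of the metric from the scattering matrix, and S\'a Barreto \cite{SB} recovered the manifold from the scattering matrix at all energies. Theorem~\ref{thm:main} is the Lorentzian counterpart of the latter result. S\'a Barreto uses the boundary control method \cite{BK}, which rests on Tataru's unique continuation theorem \cite{Ta}. That theorem fails for general smooth time-dependent coefficients \cite{Al}.

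Time-dependent metrics have been recovered from boundary measurements of linear waves under analyticity in time by Eskin \cite{Es}, and by Oksanen, Rakesh and Salo \cite{ORS} when one of the two metrics is close to the Minkowski metric. Within a fixed conformal class there are results under curvature bounds \cite{AFO}, and under the assumption of a smooth foliation by light cones \cite{FO}. Nonlinear interactions give access to more general geometries \cite{KLU,AILT}. These works concern a single equation. Our data are linear and are taken at infinity, and it is the freedom to vary the mass that removes the geometric hypotheses.

The proof of Theorem~\ref{thm:Lambda} goes as follows. A Laplace transform in the spectral parameter turns the Klein--Gordon family into the wave equation of $g-dw^2$ on $X^\circ\times\RR_w$. A pulse sent from $Y_-$ has a first front $w=-\tau(p)$, where $\tau$ is a renormalized Lorentzian distance from $Y_-$. Caustics cannot be avoided globally, but the pulse can be chosen so that this front is smooth near any given point, for both metrics at once. In the associated Gaussian coordinates the energy flux through the front controls the difference of the two operators. Since the coefficients are independent of $w$, it also controls the source term behind the front. Gronwall's inequality then gives local uniqueness, and we continue from $Y_+$ down to $Y_-$.

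The use of progressing waves with an estimate on the front comes from work on formally determined problems by Rakesh and Salo \cite{RS} and Krishnan, Rakesh and Senapati \cite{KRS}, developed further in \cite{ORS,FO}. Passing to a wave equation in one more variable is the approach of \cite{SB}, although here the new variable is spacelike. Labelling points by distance functions is familiar from the boundary control method \cite{KKL}, and our use of poles at the resonant masses follows Graham and Zworski \cite{GZ}.

Section~\ref{sec:direct} treats the direct problem with control in the spectral parameter, and Section~\ref{sec:taylor} recovers the Taylor series at $Y_+$. Sections~\ref{sec:geodesics} and~\ref{sec:waves} construct the smooth fronts and the waves that carry them. Theorem~\ref{thm:Lambda} is proved in Section~\ref{sec:recovery}, and Theorem~\ref{thm:finite} in Section~\ref{sec:finite}.

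\section{Asymptotics with a spectral parameter}\label{sec:direct}
Write $\lambda=\frac{d^2}4-z^2$ with $z\in\CC$, and $L=\operatorname{div}_g\nabla_g+V+\frac{d^2}4$. The equation becomes $(L-z^2)u=0$.

Suppose that $g=dt^2-k(t)$ in coordinates $(t,y)$. Let $\rho=(\det k)^{1/2}$ and $r=(\rho/\rho_0)^{1/2}$, where $\rho_0>0$ is independent of $t$. Then, with $\Delta_k\geq0$,
\begin{equation}\label{eq:Q}
rLr^{-1}=\pa_t^2+Q,\qquad Q=r\Delta_kr^{-1}-\frac{\pa_t^2r}{r}+V+\frac{d^2}4.
\end{equation}
For $m=e^{-zt}ru$, the equation $(L-z^2)u=r^{-1}e^{zt}f$ reads
\begin{equation}\label{eq:m}
\pa_t^2m+2z\pa_tm+Qm=f.
\end{equation}

In the collar of $Y_\pm$ we take $t=\mp\log x$, $k=x^{-2}h(x)$ and $\rho_0=(\det h(0))^{1/2}$. We write $dh$ for the density of $h(0)$. Then $x^{d/2}r$ is smooth and equals $1$ on $Y$, and
\begin{equation}\label{eq:Qcollar}
Q=x^2\Delta_{h(x)}+x^2Z+xq\sim\sum_{i\geq1}x^iQ^{(i)}.
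\end{equation}
Here $Z$ is a smooth family of vector fields on $Y$, $q$ is smooth, and the $Q^{(i)}$ are differential operators on $Y$. By b-derivatives we mean derivatives of any order, including zero, along smooth vector fields on $X$ tangent to $Y$. In the collars these fields are spanned by $\pa_t$ and $\pa_y$.

Choose finitely many vector fields $Z_i$ spanning $TY$, and set
\[
e_l(t)^2=\sum_{|\alpha|\leq l}\int\big(|\pa_tZ^\alpha m|^2+|d_yZ^\alpha m|_k^2+|Z^\alpha m|^2\big)\,dh .
\]
By \eqref{eq:Qcollar}, $\|[Z^\alpha,Q]m\|_{L^2}\leq C_lxe_l$. Differentiating $e_l$ along a solution of \eqref{eq:m} therefore gives, in either collar and with either sign,
\begin{equation}\label{eq:energy}
\pm e_l'\leq\big(C+2\max(\mp\re z,0)+C_lx\big)e_l+C_l\|f\|_{H^l}.
\end{equation}
The constants are independent of $z$, and $C$ is independent of $l$. Note that $x$ is integrable in $t$.

The next proposition is a version of the asymptotic results of \cite{V}.

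\begin{prop}\label{prop:jost}
At each end $Y_\pm$ the following hold.
\begin{enumerate}
\item If $2z$ is not a negative integer and $a\in\CI(Y_\pm)$, there is a unique solution $u=E_\pm(z)a$ such that $x^{-d/2-z}u$ is smooth up to $Y_\pm$ and equals $a$ there. It is holomorphic in these $z$ and meromorphic on $\CC$.
\item If $2z\notin\ZZ$, every solution is uniquely of the form $E_\pm(z)a+E_\pm(-z)b$.
\item If $\re z>0$ and $u$ is a solution, then $x^{z-d/2}u$ has a limit $b\in\CI(Y_\pm)$. Every $b$ occurs, and $b=0$ exactly when $u$ is in the range of $E_\pm(z)$.
\end{enumerate}
\end{prop}

\begin{proof}
A series $ru=x^z\sum x^ib_i$ is a formal solution when
\begin{equation}\label{eq:recursion}
i(i+2z)\,b_i=-\sum_{l=1}^iQ^{(l)}b_{i-l},\qquad i\geq 1.
\end{equation}
Take $b_0=a$ and truncate at a high order. Remove the error by solving the Cauchy problem with zero data at $x=\ep$, and let $\ep\to0$. By \eqref{eq:energy} the corrections converge, locally uniformly in $z$, to a function which vanishes, with all b-derivatives, to the same order as the error. By \eqref{eq:energy} again, a solution vanishing to sufficiently high order is zero. So the result is independent of the truncation. It extends to $X^\circ$ by global hyperbolicity, which proves (i).

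In the same way every formal solution is the expansion of a unique solution. This includes the formal solutions with logarithms described in the introduction, which occur when $2z\in\ZZ$. When $2z$ is a positive integer, their logarithmic terms and their terms of order lower than $x^z$ are determined by the coefficient of $x^{-z}$.

Conversely, by \eqref{eq:energy}, all b-derivatives of any solution are bounded by multiples of one fixed power of $x$. Since $Q$ gains a factor of $x$, repeated integration in $t$ of $(\pa_t^2-z^2)(ru)=-Q(ru)$ gives a complete expansion, which must be a formal solution. This proves (ii) and (iii).
\end{proof}

The remainder estimates in these expansions are locally uniform in $z\notin\frac12\ZZ$. Define $A(z)$ and $B(z)$ by
\begin{equation}\label{eq:AB}
E_-(z)a=E_+(-z)A(z)a+E_+(z)B(z)a.
\end{equation}
Thus $\cS(\lambda)(a,0)=(B(z)a,A(z)a)$ when $s_+=\frac d2+z$ and $2z\notin\ZZ$.

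The Wronskian $[u,u']=\int_\Sigma(u\pa_\nu u'-u'\pa_\nu u)$ of two solutions is independent of the Cauchy surface $\Sigma$. In a collar it equals $\int(v\pa_tv'-v'\pa_tv)\,dh$, with $v=ru$ and $v'=ru'$. Hence, with $u$ and $b$ as in (iii),
\begin{equation}\label{eq:wronskian}
[E_\pm(z)\phi,u]=\pm2z\int_{Y_\pm}\phi\, b\,dh .
\end{equation}
By continuation, \eqref{eq:wronskian} also holds for $u$ as in (ii). Pairing \eqref{eq:AB} with $E_+(\pm z)\phi$ shows that $A$ and $B$ are meromorphic on $\CC$. It also shows that $A$ is holomorphic in $\re z>0$, where $A(z)a$ is the limit of $x^{z-d/2}E_-(z)a$ at $Y_+$.

We also need bounds for large $z$. Let $x_\pm$ be a defining function of $Y_\pm$ which equals $x$ near $Y_\pm$ and $1$ near $Y_\mp$. Put $\varrho_z=x_-^{d/2+z}x_+^{d/2-z}$.

\begin{lemma}\label{lem:uniform}
\begin{enumerate}
\item On the collar of $Y_-$, the b-derivatives of $x^{-d/2-z}E_-(z)a$ are polynomially bounded in $z$ for $\re z\geq\frac14$.
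\item Let $\re z=\frac14$ and $f\in\CI(X)$. There is a solution of $(L-z^2)u=\varrho_zxf$ such that $\varrho_z^{-1}u$ is smooth up to $Y_-$ and vanishes there. The function $\varrho_z^{-1}u$ is continuous on $X$, and each of its b-derivatives is bounded by $C|z|^M\|f\|_{C^M}$ for some $C,M$. If $f=0$ in $\{T<\alpha\}$, then $u=0$ there.
\end{enumerate}
In particular, on $\re z=\frac14$ each b-derivative of $\varrho_z^{-1}E_-(z)a$ is bounded on $X$ by some $C|z|^M\|a\|_{C^M}$.
\end{lemma}

\begin{proof}
For $\re z\geq0$ the coefficients given by \eqref{eq:recursion} are bounded, and the upper bound for $e_l'$ in \eqref{eq:energy} is independent of $z$. This gives (i). With an inhomogeneous recursion it gives (ii) near $Y_-$.

On a compact time slab we use the standard energy estimate, with $|z|^2|u|^2$ included in the energy density. It is uniform on the line $\re z=\frac14$, because $z^2+|z|^2=z/2$ there.

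Near $Y_+$, \eqref{eq:energy} gives $m=O(e^{Ct})$ in all Sobolev norms on $Y_+$, with one constant $C$. Regard \eqref{eq:m} as a first order equation in $t$ for $\pa_tm$. Its source is $O(x)$ and $Q$ gains a factor of $x$. After finitely many integrations we obtain $m=O(1)$ and $\pa_tm=O(e^{-t/2})$ in all Sobolev norms. Higher $t$-derivatives are given by the equation. All constants are polynomial in $|z|$.
\end{proof}

\section{The Taylor series at infinity}\label{sec:taylor}
From here through Section~\ref{sec:recovery} we assume the hypotheses of Theorem~\ref{thm:Lambda}. Since $\Lambda$ has an accumulation point, the two spaces have the same meromorphic families $A(z)$ and $B(z)$.

\begin{prop}\label{prop:taylor}
The pairs $(h_1,V_1)$ and $(h_2,V_2)$ have the same Taylor series at $Y_+$.
\end{prop}

\begin{proof}
We may assume (b) or (c). It suffices to prove $Q_1^{(i)}=Q_2^{(i)}$ for all $i$. Indeed, the principal symbols then give the Taylor series of $h$, hence of $r$, and \eqref{eq:Q} gives that of $V$.

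Suppose that $J$ is the first index with $D=Q_1^{(J)}-Q_2^{(J)}\neq0$, and let $z_0=J/2$. Put $v_j(z)=r_jE^j_-(z)a$ in the collar of $Y_+$. By \eqref{eq:AB} and \eqref{eq:recursion},
\[
v_1(z)-v_2(z)=\frac{x^{J-z}DA(z)a}{2J(z-z_0)}+O(x^{z_0+3/4}),\qquad |z-z_0|=\tfrac14,
\]
uniformly on this circle. The left side is holomorphic inside the circle, so integration over it gives $DA(z_0)=0$. Cauchy's formula then gives
\begin{equation}\label{eq:difference}
v_1(z_0)-v_2(z_0)=\frac{x^{z_0}}{2J}DA'(z_0)a+O(x^{z_0+3/4}).
\end{equation}

We now work on $X_1$, and take transposes with respect to $dh_1$. Let $\psi$ be real with $\phi=D^t\psi\neq0$, and let $u=E_+(z_0)\phi$. By \eqref{eq:wronskian} and $DA(z_0)=0$, we have $[u,E_-(z_0)a]=0$ for all $a$. Using \eqref{eq:wronskian} and Proposition~\ref{prop:jost}(iii) at $Y_-$, we find a real $b$ with
\begin{equation}\label{eq:eigen}
u=E_+(z_0)D^t\psi=E_-(z_0)b.
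\end{equation}
In particular $u\in L^2$ and $A(z_0)b=0$. The range of $D^t$ is infinite dimensional, so $\lambda_J$ is an eigenvalue of infinite multiplicity.

Assume (b). Then $\cS_1(\lambda_J)=\cS_2(\lambda_J)$, so $E^2_-(z_0)b=E^2_+(z_0)\phi$ as well. For $a=b$ the left side of \eqref{eq:difference} is therefore $O(x^{z_0+1})$, and $DA'(z_0)b=0$.

Let $\dot u=\pa_zE_-(z)b|_{z=z_0}$, so that $(L-z_0^2)\dot u=2z_0u$. At $Y_-$ we have $r\dot u=O(x^{z_0}\log x)$. At $Y_+$, Cauchy's formula and $A(z_0)b=0$ give
\[
r\dot u=x^{-z_0}A'(z_0)b+O(x^{-z_0+3/4}).
\]
Both estimates can be differentiated in $t$. Green's formula for $u$ and $\dot u$ yields
\[
\int_{X_1}u^2\,dg_1=\int_{Y_+}\phi\,A'(z_0)b\,dh_1=\int_{Y_+}\psi\,DA'(z_0)b\,dh_1=0,
\]
a contradiction.

Assume (c). We use the following result of \cite[Section~7]{V}, which holds also at resonant masses. If $V=0$, then near $Y_+$ the Schwartz kernel of $E_+(z_0)$ is conormal to the family of backward light cones from points of $Y_+$, with nowhere vanishing principal symbol. Consequently, for a distribution $\phi$, the set $\WF(E_+(z_0)\phi)$ is the union of the null bicharacteristics whose tangential part at $Y_+$ lies in $\WF(\phi)$. Each $(y,\eta)$ contributes two bicharacteristics, lying over the light rays which reach $y$ with directions $\pm\eta$. The same holds at $Y_-$.

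By \eqref{eq:wronskian}, the pairing of $b$ with a test function is a multiple of the Wronskian of $u$ with a fixed smooth solution. So \eqref{eq:eigen} extends by continuity to distributions $\psi$, with $b$ a distribution. Choose $(y,\eta)$ in the dense set of (c) at which $D^t$ is elliptic, and choose $\psi$ whose wave front set is the ray through $(y,\eta)$. By the first equality in \eqref{eq:eigen}, $\WF(u)$ lies over exactly the two light rays in (c). By the second, these rays start at the same point of $Y_-$. This contradicts (c).
\end{proof}

\begin{cor}\label{cor:flat}
Let $\re z=\frac14$ and $K>0$. In the collar of $Y_+$, each b-derivative of $x^{-K}(E^1_-(z)a-E^2_-(z)a)$ is bounded by some $C|z|^M\|a\|_{C^M}$.
\end{cor}

\begin{proof}
For each $z$ the difference is $O(x^\infty)$, since the formal series in \eqref{eq:AB} agree. Applying $L_1-z^2$ to it gives $(L_2-L_1)E^2_-(z)a$, which is $O(x^\infty)$ with polynomial bounds by Lemma~\ref{lem:uniform}. Integrate \eqref{eq:energy} backward from $t=\infty$.
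\end{proof}

\section{Timelike geodesics and distance from $Y_-$}\label{sec:geodesics}
This section and the next concern a single space. Let $\gamma(t)$ be an inextendible future directed geodesic with $g(\dot\gamma,\dot\gamma)=1$. By (H2) it runs from $Y_-$ to $Y_+$. In the collar of $Y_\pm$ its momentum is $\mp\beta\,dx/x+\eta\cdot dy$, where $\beta=(1+x^2|\eta|_{h(x)}^2)^{1/2}$. Thus $x$ can serve as a parameter. Then $(y,\eta)$ follows the flow of the $x$-dependent Hamiltonian $\pm(\beta-1)/x$, and
\[
\frac{d}{dx}(t\pm\log x)=\pm\frac{1-\beta^{-1}}x .
\]
These expressions are smooth up to $x=0$, and $|d\eta/dx|\leq C|\eta|$. Hence $y$, $\eta$ and $t\pm\log x$ have limits at $Y_\pm$, which can be prescribed freely at either end. The limits of $(y,\eta)$ identify the symplectic manifold of unparametrized timelike geodesics with $T^*Y_-$, and also with $T^*Y_+$.

For real $c\in\CI(Y_-)$, let $t\mapsto\Gamma_c(t,y)$ be the geodesic with limit $(y,dc(y))$ at $Y_-$ along which $t-\log x\to c(y)$. With $e^{t}$ and $e^{-t}$ as coordinates at the two ends, we obtain a smooth map
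\[
\Gamma_c:[-\infty,\infty]\times Y_-\to X.
\]
Let $\ell_c(y)$ be the limit of $t+\log x$ at $Y_+$. The quantity $g(\pa_t\Gamma_c,\pa_y\Gamma_c)$ is independent of $t$, and it tends to $-dc+\eta=0$ at $Y_-$. Therefore
\[
\Gamma_c^*g=dt^2-k(t),
\]
where $k(t)$ is Riemannian wherever $d\Gamma_c$ is invertible. Near $t=-\infty$ the map $\Gamma_c$ defines another collar as in (H1), with defining function $e^t$. The same is true locally at $t=\infty$, with $e^{-t}$, where $d\Gamma_c$ is invertible.

Define
\[
\tau_c(p)=\begin{cases}\max\{t:\ \Gamma_c(t,y)=p\text{ for some }y\},&p\in X^\circ,\\
\max\{\ell_c(y):\ \Gamma_c(\infty,y)=p\},&p\in Y_+.\end{cases}
\]
A point $y$ attaining the maximum is a \emph{maximizer} for $(c,p)$.

For very negative $t_*$, the set $\Sigma=\Gamma_c(\{t_*\}\times Y_-)$ is a compact spacelike Cauchy surface. The Lorentzian distance from $\Sigma$ to a point $p$ in its future is attained by a normal geodesic, and a maximizing normal geodesic has no focal point before its endpoint \cite[Chapters~10 and~14]{ON}. So $\Gamma_c$ is onto, and $\tau_c(p)-t_*$ is this distance. Compactness of $[-\infty,\infty]\times Y_-$ gives
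\begin{equation}\label{eq:usc}
\limsup_{X^\circ\ni q\to p}\big(\tau_c(q)+\log x(q)\big)\leq\tau_c(p),\qquad p\in Y_+.
\end{equation}

For any $c'$, the reverse triangle inequality shows that $\tau_c(\Gamma_{c'}(t,y))-t$ is nondecreasing in $t$. Its limit at $-\infty$ is $c(y)-c'(y)$, since $\tau_c=\log x+c+O(x)$ near $Y_-$. Using \eqref{eq:usc} when $p\in Y_+$, we conclude that
\begin{equation}\label{eq:compare}
\tau_c(p)\geq\tau_{c'}(p)+c(y)-c'(y)\quad\text{if $y$ is a maximizer for $(c',p)$.}
\end{equation}

\begin{lemma}\label{lem:touch}
Suppose that $c-c'\geq0$ vanishes exactly at $y_0$. Then $\tau_{c'}(p)\leq\tau_c(p)$, with equality if and only if $y_0$ is a maximizer for $(c,p)$. In that case $y_0$ is the only maximizer for $(c',p)$.
\end{lemma}

\begin{proof}
By \eqref{eq:compare} the inequality holds, and equality forces every maximizer for $(c',p)$ to be $y_0$. The rest follows from $\Gamma_{c'}(\cdot,y_0)=\Gamma_c(\cdot,y_0)$.
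\end{proof}

We say that $c$ is \emph{regular at $p$} if there is exactly one maximizer $y_0$ for $(c,p)$ and $d\Gamma_c$ is invertible at $(t_0,y_0)$. Here $t_0=\tau_c(p)$ if $p\in X^\circ$, and $t_0=\infty$ if $p\in Y_+$.

\begin{lemma}\label{lem:regular}
\begin{enumerate}
\item Let $y_0$ be a maximizer for $(c,p)$. Let $\varphi\geq0$ vanish only at $y_0$, with nondegenerate Hessian there. Then $c-\kappa\varphi$ is regular at $p$ for all but finitely many $\kappa>0$.
\item Let $c$ be regular at $p$. Then $\Gamma_c$ embeds $I\times U$, for some neighborhood $U$ of $y_0$ and some neighborhood $I$ of $[-\infty,t_0]$ in $[-\infty,\infty]$. For $(t,y)$ near $(t_0,y_0)$, the point $y$ is a maximizer for $(c,\Gamma_c(t,y))$, and $\tau_c(\Gamma_c(t,y))=t$ if $t<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The maximizer is unique by Lemma~\ref{lem:touch}. The geodesics which pass through $p$, or end at $p$, form a Lagrangian submanifold of $T^*Y_-$. The differential in question is invertible exactly when this submanifold is transversal to the graph of $d(c-\kappa\varphi)$ at $(y_0,dc(y_0))$. Take coordinates in which $\varphi''(y_0)$ is the identity. Any Lagrangian subspace has the form $\{(v,v'):v\in F,\ v'-Sv\perp F\}$, with $F$ a subspace and $S$ symmetric. So transversality fails only when $\kappa$ is an eigenvalue of the compression of $c''(y_0)-S$ to $F$.

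(ii) The function $\tau_c(\Gamma_c(t,y_0))-t$ is nondecreasing and starts at $0$. Its limit at $t_0$ is at most $0$, by \eqref{eq:usc} if $t_0=\infty$. So the geodesic maximizes up to $t_0$, and has no earlier focal point. Thus $d\Gamma_c$ is invertible along $[-\infty,t_0]\times\{y_0\}$. As $\Gamma_c$ is injective on this compact segment, it embeds a neighborhood of it.

Let $(t_i,y_i)\to(t_0,y_0)$, and let $(t_i',y_i')$ be a maximizing preimage of $\Gamma_c(t_i,y_i)$. Such preimages maximize $t+\log x_+\circ\Gamma_c$, which is continuous on $(-\infty,\infty]\times Y_-$. Hence every limit point of $(t_i',y_i')$ is a maximizing preimage of $p$, and equals $(t_0,y_0)$. By injectivity, $(t_i',y_i')=(t_i,y_i)$ for large $i$.
\end{proof}

\section{Progressing waves}\label{sec:waves}
For real $c,a\in\CI(Y_-)$ let
\begin{equation}\label{eq:incident}
u_z=E_-(z)\big(e^{(z+d/2)c}a\big).
\end{equation}
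This is the solution $E_-(z)a$ for the collar defined by $\Gamma_c$. For $p\in Y_+$, the value of a solution $u$ at $p$ will mean the limit of $x^{z-d/2}u$. If $F$ is polynomially bounded on the line $\re z=\frac14$, we write
\[
F^\sharp(w)=\frac1{2\pi i}\int_{\re z=1/4}e^{zw}F(z)\,dz
\]
for its inverse Laplace transform, a distribution on $\RR$.

\begin{lemma}\label{lem:support}
For $p\in X^\circ\cup Y_+$, the transform of $z\mapsto u_z(p)$ is supported in $w\geq-\tau_c(p)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:uniform}, the transform $u^\sharp$ is defined on $X^\circ\times\RR$. It solves $(L-\pa_w^2)u^\sharp=0$, a wave equation for the globally hyperbolic metric $g-dw^2$. In the collar defined by $\Gamma_c$, the function $e^{-zt}u_z$ is holomorphic and polynomially bounded in $\re z\geq\frac14$. So $u^\sharp=0$ there for $w<-t$, by the Paley--Wiener theorem.

Along a causal curve of $g-dw^2$, the change in $w$ is at most the length of the projection to $X^\circ$. Therefore, if $w<-\tau_c(p)$, the past of $(p,w)$ meets $\Sigma\times\RR$ only where $w<-t_*$. Finite speed of propagation proves the lemma for $p\in X^\circ$.

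For $q\in X^\circ$, the transform of $x^{z-d/2}u_z(q)$ is then supported in $w\geq-\tau_c(q)-\log x(q)$. Let $q\to p\in Y_+$, and use Lemma~\ref{lem:uniform} and \eqref{eq:usc}.
\end{proof}

Now let $c$ be regular at $p$. On the tube $I\times U$ of Lemma~\ref{lem:regular} we use \eqref{eq:Q} with $\rho_0=\lim_{t\to-\infty}e^{dt}\rho$. Then $Q$ has the form \eqref{eq:Qcollar} at each infinite end of the tube.

\begin{lemma}\label{lem:wave}
Let $a\in\CI_c(U)$ be real, and $m=e^{-zt}r\,u_z\circ\Gamma_c$. For $(t,y)$ near $(t_0,y_0)$ one has $m=a+O(|z|^{-1})$ uniformly on $\re z=\frac14$, and
\[
m^\sharp(s)=a(y)\delta(s)+W(t,y,s).
\]
The function $W$ is real, vanishes for $s<0$, and is smooth in $s\geq0$. For each multi-index $\alpha$, the function $e^{-s/4}\pa^\alpha_{t,y,s}W$ is bounded in $L^2((0,\infty)_s)$, uniformly in $(t,y)$. Moreover
\begin{equation}\label{eq:goursat}
\pa_t^2W+2\pa_t\pa_sW+QW=0\quad(s>0),\qquad 2\pa_tW|_{s=0}=-Qa.
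\end{equation}
\end{lemma}

\begin{proof}
Set $a_0=a$, and solve
\[
2\pa_ta_{i+1}=-(\pa_t^2+Q)a_i,\qquad a_{i+1}|_{t=-\infty}=0.
\]
The operator $\pa_t^2+Q$ maps $\CI(I\times U)$ into $x\CI(I\times U)$. So every $a_i$ is smooth on $I\times U$, including the infinite ends, and is supported over $\supp a$. The function $u^N=r^{-1}e^{zt}\sum_{i\leq N}a_iz^{-i}$ satisfies
\[
(L-z^2)u^N=r^{-1}e^{zt}z^{-N}(\pa_t^2+Q)a_N=\varrho_zxf_N,\qquad\|f_N\|_{C^M}=O(|z|^{M-N}).
\]

If $t_0=\infty$, extend $u^N$ by zero and apply Lemma~\ref{lem:uniform}(ii) to $f_N$. By uniqueness in Proposition~\ref{prop:jost}, the resulting solution is $u^N-u_z$. If $t_0<\infty$, first multiply $u^N$ by a cutoff in $t$ which equals $1$ slightly beyond $t_0$. We may take $U$ so small that the additional error is supported in $\{T>T(p)+\ep\}$. It then has no effect near $p$. Since $N$ is arbitrary, in both cases
\[
m\sim\sum_{i\geq0}a_iz^{-i}
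\]
near $(t_0,y_0)$, uniformly with all derivatives in $t$ and $y$.

For $i\geq1$ the transform of $z^{-i}$ is $s_+^{i-1}/(i-1)!$. By Plancherel's theorem, the transform of an $O(|z|^{-N-1})$ remainder lies in $e^{s/4}H^N(\RR)$. Lemmas~\ref{lem:support} and~\ref{lem:regular}(ii) show that $m^\sharp(s)=r\,u^\sharp(s-t)$ vanishes for $s<0$. This gives the asserted regularity, and $W|_{s=0}=a_1$. Now \eqref{eq:goursat} follows from \eqref{eq:m} and the equation for $a_1$. Finally $W$ is real since $u_{\bar z}=\overline{u_z}$.
\end{proof}

\section{Recovery of the metric}\label{sec:recovery}
We return to the two spaces. Let $p_1\in X_1$ and $p_2\in X_2$ be either both interior points or both in $Y_+$. We call them \emph{partners} if
\[
(E^1_-(z)a)(p_1)=(E^2_-(z)a)(p_2)\quad\text{for all }a\in\CI(Y_-)\text{ and }\re z=\tfrac14.
\]
Since the two spaces have the same $A(z)$, each point of $Y_+$ is its own partner.

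\begin{lemma}\label{lem:partners}
If $p_1,p_2$ are partners, then for every $c$ one has $\tau^1_c(p_1)=\tau^2_c(p_2)$, with the same maximizers. Consequently an interior point of either space has at most one partner, and some $c$ is regular at both $p_1$ and $p_2$.
\end{lemma}

\begin{proof}
Let $\tau=\tau^1_c(p_1)$, with maximizer $y_0$. Lemmas~\ref{lem:touch} and~\ref{lem:regular} give $c'=c-\kappa\varphi$, regular at $p_1$, with $\tau^1_{c'}(p_1)=\tau$. Form \eqref{eq:incident} in both spaces, using $c'$ and an amplitude supported near $y_0$ with $a(y_0)=1$. By Lemma~\ref{lem:wave},
\[
u^1_z(p_1)=e^{z\tau}\big(C+O(|z|^{-1})\big),\qquad C>0.
\]
The transform is $C\delta(w+\tau)$ plus a locally square integrable function, so its support contains $-\tau$. Since $u^2_z(p_2)=u^1_z(p_1)$, Lemma~\ref{lem:support} gives $\tau\leq\tau^2_{c'}(p_2)\leq\tau^2_c(p_2)$. The reverse inequality holds by symmetry.

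By Lemma~\ref{lem:touch}, the function $c\mapsto\tau_c(p)$ determines the maximizers. An interior point $p$ is determined by $\tau_c(p)$ and one maximizer. For the last claim, choose $\kappa$ in Lemma~\ref{lem:regular}(i) outside the exceptional sets of both spaces.
\end{proof}

Call a point of $X_1^\circ$ \emph{good} if every $q$ in a neighborhood of it has a partner $\Phi(q)$, and on this neighborhood $\Phi$ is a local isometry with $\Phi^*V_2=V_1$. The main step is the following.

\begin{prop}\label{prop:step}
Suppose that one of the following holds:
\begin{itemize}
\item[(I)] $p\in X_1^\circ$, and all interior points with $T_1>T_1(p)$ are good;
\item[(II)] $p\in Y_+$.
\end{itemize}
Then all points of $X_1^\circ$ near $p$ are good.
\end{prop}

\begin{proof}
We first check that $p$ has a partner in case (I). Take $c$ regular at $p$. For $t$ slightly larger than $t_0$ the point $\Gamma^1_c(t,y_0)$ is good. By Lemmas~\ref{lem:regular}(ii) and~\ref{lem:partners} its partner is $\Gamma^2_c(t,y_0)$. Letting $t\to t_0$ shows that $\Gamma^2_c(t_0,y_0)$ is a partner of $p$.

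In both cases we can now choose $c$ regular at $p$ and at its partner. Write $\Gamma_j=\Gamma^j_c$. The point $(t_0,y_0)$ is the same for the two spaces, and we obtain $k_j$, $r_j$, $\rho_{0,j}$, $Q_j$ on a common tube. Take coordinates $y$ centered at $y_0$. Let $a$ range over a finite subset of $\CI_c(U)$ whose elements agree near $y_0$ with the monomials
\begin{equation}\label{eq:monomials}
1,\qquad y^i,\qquad y^iy^l .
\end{equation}
For each $a$ let $m_j$, $W_j$ be as in Lemma~\ref{lem:wave}, and put $H=W_1-W_2$. We work near $(t_0,y_0)$ throughout.

\emph{Step 1: $H$ vanishes in the future.} In case (I), let $O=\{T_1\circ\Gamma_1>T_1(p)\}$. On $O$ we have $\Phi\circ\Gamma_1=\Gamma_2$, by Lemmas~\ref{lem:regular}(ii) and~\ref{lem:partners}. Hence $k_1=k_2$ and $m_1/r_1=m_2/r_2$ on $O$. Letting $|z|\to\infty$, for the amplitude equal to $1$ near $y_0$, gives $r_1=r_2$ on $O$. Thus $\rho_{0,1}=\rho_{0,2}$ near $y_0$, and $H=0$ over $O$.

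In case (II), apply the same two lemmas to the points of $Y_+$ near $p$. They give $\Gamma_1(\infty,y)=\Gamma_2(\infty,y)$ and $\ell_c^1(y)=\ell_c^2(y)$. Regard $\ell_c$ as a function of the endpoint. Then $t=-\log x+\ell_c+O(x)$ on each tube, so the limit of $\eta$ at $Y_+$ is $d\ell_c$. The two families of geodesics therefore have the same limiting data at $Y_+$. By Proposition~\ref{prop:taylor}, $\Gamma_1$ and $\Gamma_2$ agree to infinite order at $t=\infty$, as maps into the collar. Comparing the values of $u^j_z$ on $Y_+$ as $|z|\to\infty$ gives $\rho_{0,1}=\rho_{0,2}$ again. Hence $r_1/r_2=1+O(x^\infty)$.

Corollary~\ref{cor:flat} now shows that, for every $K$, each $(t,y)$-derivative of $m_1-m_2$ is $O(e^{-Kt}|z|^M)$ for some $M$. The corresponding derivative of $e^{-s/4}H$ is thus $O(e^{-Kt})$ in $H^{-M-1}(\RR_s)$. By Lemma~\ref{lem:wave} it is also bounded in every Sobolev space of positive order on $s>0$. Interpolation on the half-line gives
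\begin{equation}\label{eq:Hflat}
\|e^{-s/4}\pa^\alpha H\|_{L^2(s>0)}=O(e^{-Kt})\quad\text{for all }K,\alpha,
\end{equation}
uniformly in $y$.

\emph{Step 2: a future cone.} We choose balls $\Omega_t=\{|y|\leq R(t)\}$, $t_1<t<t_2$, such that
\begin{equation}\label{eq:speed}
R'(t)\geq|\nu|_{k_1}\quad\text{for all Euclidean unit covectors $\nu$ over $\pa\Omega_t$.}
\end{equation}
In case (II), $|\nu|_{k_1}\leq C_0e^{-t}$. We take $R(t)=\ep-C_0e^{-t}$, with $\ep$ small, $t_1$ large and $t_2=\infty$.

In case (I) we may assume that $k_1$ is Euclidean at $(t_0,y_0)$. Take
\[
t_1=t_0-\ep\ep',\qquad t_2=t_0+\ep',\qquad R(t)=(1+\ep)(t-t_1).
\]
Choose first $\ep$ and then $\ep'$ small. Then \eqref{eq:speed} holds, and $\{t_2\}\times\Omega_{t_2}\subset O$ because $dT_1$ is timelike.

In both cases the union of the balls contains all $(t,y)$ near $(t_0,y_0)$ with $t<\infty$.

\emph{Step 3: the flux through the front.} By \eqref{eq:goursat},
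\begin{equation}\label{eq:H}
\begin{gathered}
\pa_t^2H+2\pa_t\pa_sH+Q_1H=F:=-(Q_1-Q_2)W_2\quad(s>0),\\
2\pa_tH|_{s=0}=-(Q_1-Q_2)a.
\end{gathered}
\end{equation}
Write $Q_1-Q_2=\sum_{|\alpha|\leq2}q_\alpha(t,y)\pa_y^\alpha$, and let $\sigma(t)^2=\sum_\alpha\int_{\Omega_t}q_\alpha^2\,dy$. The $q_\alpha$ are recovered from the action of $Q_1-Q_2$ on the monomials \eqref{eq:monomials} by a triangular system with bounded coefficients. Hence, for some $c_0>0$,
\begin{equation}\label{eq:flux}
\sum_a\int_{\Omega_t}(\pa_tH)^2|_{s=0}\,dy\geq c_0\,\sigma(t)^2 .
\end{equation}
The $q_\alpha$ do not depend on $s$. So the uniform bounds on $W_2$ give
\begin{equation}\label{eq:source}
\sum_a\int_0^\infty\!\!\int_{\Omega_t}F^2e^{-s/2}\,dy\,ds\leq C\sigma(t)^2.
\end{equation}

Define
\[
\cE(t)=\frac12\sum_a\int_0^\infty\!\!\int_{\Omega_t}\big((\pa_tH)^2+|d_yH|_{k_1}^2+H^2\big)e^{-s/2}\,dy\,ds.
\]
We have $Q_1=-\pa_ik_1^{il}\pa_l+b^i\pa_i+b_0$, where
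\[
|b\cdot\xi|\leq C|\xi|_{k_1},\qquad |b_0|\leq C,\qquad |\pa_tk_1^{il}\xi_i\xi_l|\leq C|\xi|_{k_1}^2 .
\]
In case (II) these bounds are uniform as $t\to\infty$, by \eqref{eq:Qcollar}. Differentiate $\cE$, integrate by parts in $y$, and use \eqref{eq:H}. The terms on $\pa\Omega_t$ have nonnegative sum by \eqref{eq:speed}. Thus
\[
\cE'\geq\sum_a\int_0^\infty\!\!\int_{\Omega_t}\pa_tH\,(F-2\pa_s\pa_tH)\,e^{-s/2}\,dy\,ds-C\cE.
\]
Integration by parts in $s$ gives
\[
-2\int_0^\infty\pa_tH\,\pa_s\pa_tH\,e^{-s/2}\,ds=(\pa_tH)^2|_{s=0}-\frac12\int_0^\infty(\pa_tH)^2e^{-s/2}\,ds.
\]
With \eqref{eq:flux} and \eqref{eq:source} we arrive at
\[
\cE'\geq c_0\sigma^2-C\sigma\cE^{1/2}-C\cE\geq\frac{c_0}2\sigma^2-C_1\cE.
\]
So $e^{C_1t}\cE$ is nonnegative and nondecreasing. By Step~1, in particular \eqref{eq:Hflat} in case (II), it tends to $0$ as $t\to t_2$. Hence $\cE=0$, and then $\sigma=0$.

\emph{Step 4: conclusion.} We have shown $Q_1=Q_2$ on the cone. The principal parts give $k_1=k_2$. Since $\rho_{0,1}=\rho_{0,2}$, we get $r_1=r_2$, and \eqref{eq:Q} gives $V_1\circ\Gamma_1=V_2\circ\Gamma_2$. So $\Gamma_2\circ\Gamma_1^{-1}$ is an isometry there which preserves the potential.

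For arbitrary $a\in\CI(Y_-)$ and $\re z=\frac14$, the two functions $(E^j_-(z)a)\circ\Gamma_j$ now solve the same equation on the cone. They agree on $O$ in case (I), and to infinite order at $t=\infty$ in case (II). The standard energy estimate on the balls $\Omega_t$ shows that they agree on the cone. Thus $\Gamma_2(t,y)$ is the partner of $\Gamma_1(t,y)$ there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Lambda}]
By case (II) and compactness of $Y_+$, all interior points with $T_1>\alpha$ are good when $\alpha$ is close to $1$. Let $\alpha_0\geq-1$ be the infimum of such $\alpha$. If $\alpha_0>-1$, then case (I) applies at every point of the compact set $\{T_1=\alpha_0\}$, which contradicts the definition of $\alpha_0$. So every point is good, and the partner map $\Phi:X_1^\circ\to X_2^\circ$ is a local isometry with $\Phi^*V_2=V_1$.

After Proposition~\ref{prop:taylor} the argument is symmetric in the two spaces. Hence every point of $X_2^\circ$ also has exactly one partner, and $\Phi$ is bijective.

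Near $Y_-$ we have $\Gamma^j_0(t,y)=(e^t,y)$ and $\tau^j_0=\log x$. So $\Phi$ is the identity there, by Lemma~\ref{lem:partners}. At $Y_+$ it agrees with the identity to infinite order, by Step~1. It therefore maps the geodesic $t\mapsto(e^{-t},y)$ to a geodesic with the same limiting data, which is again $t\mapsto(e^{-t},y)$. So $\Phi$ is the identity near $Y_+$ as well.
\end{proof}

\section{Finitely many masses}\label{sec:finite}
The notation in this section is independent of Sections~\ref{sec:direct}--\ref{sec:recovery}. Let $d\geq2$, $\nu=(d-1)/2$, and let $\Lambda$ consist of the distinct real numbers $\lambda_1,\dots,\lambda_N$.

Consider the metric $e^{2f(\theta)}(d\theta^2-g_{\mathbb S^d})$. On spherical harmonics of degree $k$, the Klein--Gordon equation for $u=e^{-\nu f}v$ is
\begin{equation}\label{eq:mode}
\begin{gathered}
v''+(\omega^2+q)v=0,\\
\omega^2=k(k+d-1)+\lambda,\qquad q=\lambda(e^{2f}-1)-\nu f''-\nu^2f'^2.
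\end{gathered}
\end{equation}
We construct a bump $f$ which reflects none of the high modes for $\lambda\in\Lambda$. These modes then cannot detect where the bump is.

\begin{prop}\label{prop:bump}
There are $k_0$ and a real nonzero $f\in\CI_c(\RR)$ with the following property. For $k>k_0$ and $\lambda\in\Lambda$ one has $\omega>0$, and the solution of \eqref{eq:mode} which equals $e^{i\omega\theta}$ to the left of $\supp f$ is a multiple of $e^{i\omega\theta}$ to the right.
\end{prop}

\begin{proof}
It suffices to find, for each such $k$ and $\lambda$, a compactly supported solution of
\begin{equation}\label{eq:riccati}
\psi'+2i\omega\psi+\psi^2+q=0,
\end{equation}
for then $v=\exp(i\omega\theta+\int_{-\infty}^\theta\psi)$ solves \eqref{eq:mode}.

Write $\hat f(\xi)=\int e^{i\xi\theta}f\,d\theta$ and $\mu(\xi)=e^{|\xi|^{1/2}}$. For $j=0,1,2$, let $\cA^j$ be the Banach space of complex functions supported in $K=[0,N\pi+1]$ with
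\[
\|f\|_j=\sup_{\xi\in\RR}\langle\xi\rangle^j\mu(\xi)|\hat f(\xi)|<\infty.
\]
Its elements are smooth. Multiplication is bounded on $\cA^j$, because
\[
|\eta|^{1/2}+|\xi-\eta|^{1/2}-|\xi|^{1/2}\geq\tfrac12\min(|\eta|,|\xi-\eta|)^{1/2}.
\]
Compactly supported functions of Gevrey order $3/2$ have Fourier transforms which are $O(e^{-\ep|\xi|^{2/3}})$ in horizontal strips. Multiplying $f$ by such a function equal to $1$ on $K$ shows that the bound on $\hat f$ extends, up to a constant, to each horizontal strip. Fix a function $\chi$ of this Gevrey class, supported in $[0,1]$, with integral $1$.

For large $k$ put $\kappa=k+\nu$ and $\lambda=k\zeta$, where $\zeta$ is complex and $|\zeta|<1$. Then
\begin{equation}\label{eq:omega}
2\omega=2\kappa+\zeta+O(k^{-1}).
\end{equation}
For $\phi\in\cA^j$, let $\mathcal J\phi$ be the unique function $\psi$ supported in $K$ with
\[
\psi'+2i\omega\psi=\phi-\hat\phi(2\omega)\,\chi e^{-2i\omega\theta}.
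\]
Then $-i(\xi-2\omega)\hat\psi(\xi)=\hat\phi(\xi)-\hat\phi(2\omega)\hat\chi(\xi-2\omega)$. Using the maximum principle near $\xi=2\omega$, we get
\[
|\hat\psi(\xi)|\leq C\|\phi\|_j\,\langle\xi\rangle^{-j}\langle\xi-2\kappa\rangle^{-1}\mu(\xi)^{-1}.
\]
Thus $\mathcal J:\cA^0\to\cA^0$ and $k\mathcal J:\cA^1\to\cA^0$ are bounded uniformly in $k$ and $\zeta$.

For $f$ in a small ball of $\cA^2$, independent of $k$, it follows that $\|\mathcal Jq\|_0\leq C\|f\|_2$. The contraction principle gives a solution of $\psi=-\mathcal J(q+\psi^2)$, holomorphic in $(f,\zeta)$, with $\|\psi\|_0\leq C\|f\|_2$. It solves \eqref{eq:riccati} whenever
\[
G_k(f,\zeta)=\mu(2\kappa)\,\widehat{(q+\psi^2)}(2\omega)
\]
vanishes. The functions $G_k$ are holomorphic and bounded by $C\|f\|_2$. By \eqref{eq:omega}, the linearization of $G_k$ at $f=0$ is
\begin{equation}\label{eq:linear}
\mu(2\kappa)(2\lambda+4\nu\omega^2)\hat f(2\omega)=4\nu\kappa^2\mu(2\kappa)\hat f(2\kappa+\zeta)+O(k^{-1})\|f\|_2.
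\end{equation}

We need $G_k$ to vanish at the points $\zeta=\lambda_i/k$. This is equivalent to the vanishing of the divided differences
\[
\cG_{k,l}(f)=\frac1{2\pi i}\oint_{|\zeta|=1/2}\frac{G_k(f,\zeta)\,d\zeta}{(\zeta-\lambda_1/k)\cdots(\zeta-\lambda_{l+1}/k)},\qquad0\leq l<N.
\]
The map $\cG=(\cG_{k,l})_{k\geq k_0,\,l<N}$ is bounded and holomorphic from the ball to $\ell^\infty$, and $\cG(0)=0$. By \eqref{eq:linear}, its derivative at $0$ differs in norm by $O(k_0^{-1})$ from
\[
\cG^0f=\big(4\nu\kappa^2\mu(2\kappa)\hat f^{(l)}(2\kappa)/l!\big)_{k,l}.
\]

We construct a right inverse of $\cG^0$ with values in real functions. Choose polynomials $P_l$ such that
\[
\hat\chi_l(\xi)=P_l(\xi)\,\xi^{-N}(e^{i\pi\xi}-1)^N\hat\chi(\xi)
\]
equals $\xi^l+O(\xi^N)$ at $0$. Then $\chi_l$ is supported in $K$, and $\hat\chi_l$ vanishes to order $N$ on $2\ZZ\setminus\{0\}$. For $b\in\ell^\infty$ set
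\[
f=2\re\sum_{k,l}\frac{b_{k,l}\,\chi_l(\theta)e^{-2i\kappa\theta}}{4\nu\kappa^2\mu(2\kappa)}.
\]
Sums and differences of the frequencies $2\kappa$ are even integers, so $\cG^0f=b$. Also $\|f\|_2\leq C\|b\|_\infty$, with $C$ independent of $k_0$.

For large $k_0$, the restriction of $\cG$ to real functions is therefore a submersion at $0$, and its image contains a neighborhood of $0$. Choose a real $f$ with $\cG_{k_0,0}(f)\neq0$ and $\cG_{k,l}(f)=0$ for all $k>k_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Take $f$ from Proposition~\ref{prop:bump}, translated so that the convex hull of its support is $[0,b]$. Let $M>4N(k_0+1)$. Choose $\Theta$ and $f_0\in\CI((0,\Theta))$ equal to $-\log\sin\theta$ near $0$ and to $-\log\sin(\Theta-\theta)$ near $\Theta$. We require that the zero set of $f_0$ has a component $I$ of length greater than $Mb$. Consider the metrics
\[
e^{2F}(d\theta^2-g_{\mathbb S^d}),\qquad F(\theta)=f_0(\theta)+\sum_{i=1}^Mf(\theta-\theta_i),
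\]
where $\theta_1<\dots<\theta_M$ and the intervals $[\theta_i,\theta_i+b]$ are disjoint and interior to $I$. These metrics are asymptotically de Sitter. They agree outside $I$, and equal the de Sitter metric near the boundary.

Let $\lambda\in\Lambda$. For $k>k_0$, each bump multiplies $e^{i\omega\theta}$ by a constant which does not depend on its position, and multiplies $e^{-i\omega\theta}$ by the conjugate constant. So the transfer matrix of \eqref{eq:mode} across $I$ is independent of the $\theta_i$. The entries of the remaining transfer matrices, with $k\leq k_0$, are $4N(k_0+1)$ smooth real functions of $M$ variables. By the constant rank theorem, applied near a point of maximal rank, they are constant along some nonconstant curve. Along this curve the Cauchy evolution across $I$ is constant for each $\lambda\in\Lambda$, and so is $\cS(\lambda)$.

It remains to distinguish the metrics. The scalar curvature is a constant multiple of
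\[
e^{-2F}\big(2F''+(d-1)(F'^2+1)\big).
\]
Let $\mathcal O$ be the interior of the set where it takes the same value as for $F=0$. Let $I'$ be a gap, that is, a component of the interior of $I$ with the intervals $[\theta_i,\theta_i+b]$ removed. By uniqueness for ordinary differential equations, $I'\times\mathbb S^d$ is a component of $\mathcal O$. Along the curve the length of some gap varies, so the volume of the corresponding component takes uncountably many values. The volumes of the components of $\mathcal O$ form a countable set which is an isometry invariant. Hence the curve meets uncountably many isometry classes.
\end{proof}

\end{document}
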